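\documentclass[12pt,a4paper]{article}
\usepackage{latexsym,amssymb,amsmath}
\usepackage{sectsty}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Defn}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ass}{Assumption}
\newenvironment{Proof}{\par\begin{trivlist}\item[]{\bf Proof.\ }}{\hfill $\square$ \end{trivlist}\par}
\newenvironment{tProof}[1]{\par\begin{trivlist}\item[]{\bf Proof of #1.\ }}{\hfill $\square$ \end{trivlist}\par}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\gm}{\gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\Gm}{\Gamma}
\newcommand{\Lm}{\Lambda}
\newcommand{\e}{\mathrm{e}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
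\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\GL}{GL}
\allsectionsfont{\normalsize\sc\center}

\title{\sf Almost nonnegative Ricci curvature and fundamental groups without a dimension bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Gromov's conjecture, now a theorem, says that a closed $n$-manifold with
$\Ric \cdot \diam^2 \ge -\ep(n)$ has a virtually nilpotent fundamental group.
By comparing heat distributions instead of volumes, we remove the dimension
from this statement for linear and for solvable groups.
Such a group is the fundamental group of almost nonnegatively Ricci curved
manifolds, of unrestricted dimension, only if it is virtually nilpotent.
For an arbitrary fundamental group, a universal $\ep$ forces the commutator
subgroup to be finitely generated, and an $\ep$ depending only on $d$ forces
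every $d$-dimensional representation to have virtually polycyclic image.
The latter cannot be improved to virtually nilpotent.
All results hold for the Bakry--\'Emery tensor with an arbitrary weight.
\end{abstract}

\noindent\textbf{Keywords:} Ricci curvature, fundamental group, heat distribution,
total variation, Harnack inequality, random partition

\medskip
\noindent\textbf{Mathematics Subject Classification (2020):} 53C21, 53C23, 58J65, 20F65, 20E08

\section{Introduction}

A lower Ricci curvature bound has two kinds of consequences.
Volume comparison and Gromov--Hausdorff compactness depend on the dimension.
Many estimates for the heat flow do not.
One of the latter is the comparison of total variations that Kuwada and Sturm
\cite{KS} derived from the coupling by reflection. It holds for a curvature
bound of either sign and allows the dimension parameter to be infinite.
The structure theory of fundamental groups under a negative lower bound,
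on the other hand, has been built on consequences of the first kind.
In this article we show that a substantial part of that theory follows from
heat flow estimates and is therefore independent of the dimension.

A group is called linear if it embeds in $\GL_d(F)$ for some $d$ and some field $F$.
It has a property \emph{virtually} if a subgroup of finite index has it.
In its simplest form, our result reads:

\begin{Thm}\label{th:intro}
Let $\Gm$ be a finitely generated group which is linear or virtually solvable.
Then the following are equivalent:
\begin{enumerate}
\item For every $\ep>0$ there is a closed Riemannian manifold $M$, whose
dimension may depend on $\ep$, with $\pi_1(M)\cong\Gm$ and
$\Ric\cdot\diam(M)^2\ge-\ep$.
\item $\Gm$ is virtually nilpotent.
\end{enumerate}
\end{Thm}

\noindent
Theorem~\ref{th:kappa} also allows weights and quotients of $\pi_1(M)$.
Theorem~\ref{th:linear} is a uniform version, in which the degree of a
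representation takes the place of the dimension of the manifold.

To put this in context, we recall what is known in a fixed dimension $n$.
Gromov conjectured that there is $\ep(n)>0$ such that
$\Ric\cdot\diam^2\ge-\ep(n)$ makes $\pi_1(M)$ virtually nilpotent.
This was settled through the work of Cheeger and Colding \cite{CC} and of
Kapovitch and Wilking \cite{KW}. Breuillard, Green and Tao \cite{BGT} gave
another proof by means of approximate groups. For weighted manifolds of fixed
dimension with bounds on the weight, see \cite{Jar,WW}.
For a fixed linear or solvable group there is a shorter route, which goes back
to Milnor \cite{Mil}. If such a group is not virtually nilpotent, it has
uniform exponential growth \cite{BG,EMO,Osin}, while the volume entropy is at
most $\sqrt{(n-1)|K|}$ when $\Ric\ge K$ with $K\le0$. This gives
\begin{equation}\label{eq:old}
|K|\diam(M)^2\ge \frac{c(\Gm)}{n}.
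\end{equation}
All these arguments rest on the Bishop--Gromov inequality, and they give
nothing as $n\to\infty$. Theorem~\ref{th:intro} removes the factor $1/n$ from
\eqref{eq:old}.

Part of our conclusions requires no assumption on the group, and then the
constant is universal.

\begin{Cor}\label{cor:intro}
Let $M$ be a closed Riemannian manifold of any dimension with
$\Ric\cdot\diam(M)^2\ge-10^{-16}$.
Then every isometric action of $\pi_1(M)$ on an $\R$-tree has a fixed point or
an invariant line, and the commutator subgroup of $\pi_1(M)$ is finitely generated.
\end{Cor}

\noindent
No universal constant gives virtual nilpotency, even for subgroups of
$\GL_2(\R)$ (Proposition~\ref{prop:example}).

The proof has two parts. The total variation estimate of \cite{KS} shows that
the heat distribution is almost invariant under short loops. This is a
quantitative form of the classical passage from the Liouville property to
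amenability, and it excludes free groups with short generators.
Almost invariance cannot distinguish a solvable group from a nilpotent one,
since both are amenable. For this we prove a packing inequality
(Theorem~\ref{th:main}), which replaces volume comparison.
Suppose that the group acts on a tree. By concentration of measure and symmetry
of the heat kernel, a diffusion started in a deep branch is still found there,
with definite probability, after a time comparable to the square of the depth.
By a Harnack inequality, the diffusion started at the root gives definite mass
to the same branch. Hence there cannot be exponentially many branches.

Several ingredients come from earlier work. The Harnack inequality is Wang's
\cite{Wang}. Padded random partitions are a standard tool in metric geometry
\cite{LN}, and Naor and Silberman \cite{NS} combined them with Poincar\'e
inequalities. Concentration of tree-valued maps was studied by Funano
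\cite{Fun}. Counting disjoint translates against a Gaussian lower bound is the
usual proof of the dual Sudakov inequality \cite{LT}. The reduction of solvable
groups to affine groups follows Groves \cite{Gro} and Breuillard \cite{Br1}.

We do not prove Theorem~\ref{th:intro} for arbitrary finitely generated groups,
and we do not know whether it holds for them. No attempt is made to optimize
the constants.

Section~2 contains the precise statements, and section~3 proves the packing
inequality. It is applied to trees in section~4 and to affine actions in
section~5. In section~6 we combine these results with the total variation
estimate to treat linear and solvable groups. Section~7 discusses sharpness.

\section{Framework and the main results}

Let $(M,g)$ be a closed connected Riemannian manifold and $f\in C^\infty(M)$.
The operator $\mathcal L=\Delta+\nabla f$ is symmetric with respect to
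$\mathfrak m=\e^f\vol$. Let $\Gm$ be a quotient of $\pi_1(M)$ and $\hat M$ the
corresponding normal covering, on which $\Gm$ acts freely. We lift $g$, $f$,
$\mathcal L$ and $\mathfrak m$ to $\hat M$ and denote the distance there by $d$.

\begin{Ass}\label{ass}
For some $\ep>0$ and $D\ge\diam(M)$,
\[
\Ric-\Hess f\ge-\frac{\ep}{D^2}\,g .
\]
\end{Ass}
Neither the dimension nor $f$ is restricted. Fix $o\in\hat M$ and set
\[
S:=\{\gm\in\Gm \mid d(o,\gm o)\le 3D\}.
\]
This is a finite symmetric generating set containing the identity.

\begin{Defn}\label{def:pad}
Let $k\in\N$. A set $E\subset\Gm$ is \emph{$k$-padding} if there is a random
partition of $\Gm$ with the following properties:
\begin{enumerate}
\item $\gm^{-1}\gm'\in E$ whenever $\gm$ and $\gm'$ lie in the same cell.
\item For each $\gm\in\Gm$, the set $\gm S^k$ lies in a single cell with
probability at least $3/4$.
\end{enumerate}
\end{Defn}
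The cells may be infinite, and the law of the partition need not be invariant.
Our main analytic result is the following packing inequality.

\begin{Thm}\label{th:main}
Suppose that Assumption~\ref{ass} holds. Let $k,r\in\N$ with $\ep k^2\le1$, and
let $E$ be $k$-padding. If $W\subset S^r$ and the sets $wE$, $w\in W$, are
pairwise disjoint, then
\begin{equation}\label{eq:pack}
|W|\le 256\exp\left(\frac{800\,r^2}{k^2}\right).
\end{equation}
\end{Thm}

It has two geometric consequences. Set $\ep_0:=10^{-16}$.

\begin{Thm}\label{th:tree}
Suppose that Assumption~\ref{ass} holds with $\ep\le\ep_0$. Then every
isometric action of $\Gm$ on an $\R$-tree has a fixed point or an invariant
line. Moreover, $[\Gm,\Gm]$ is finitely generated.
\end{Thm}

This contains Corollary~\ref{cor:intro}. For a field $F$, let $\Aff(F)$ be the
group of maps $z\mapsto az+b$ with $a\in F^\times$ and $b\in F$.

\begin{Thm}\label{th:affine}
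Suppose that Assumption~\ref{ass} holds. Let $\Gm$ act on $\C$ by affine maps
$\gm z=a(\gm)z+b(\gm)$ without a common fixed point, and set
$\tau:=\max_{s\in S}\log|a(s)|$. Then $\ep\ge\ep_0\min\{\tau,1\}^2$.
\end{Thm}

From these and the total variation estimate we obtain our main results on groups.

\begin{Thm}\label{th:linear}
For each $d\in\N$ there is $\ep_d>0$ such that the following hold whenever
Assumption~\ref{ass} is satisfied with $\ep\le\ep_d$:
\begin{enumerate}
\item For any field $F$, every homomorphism $\Gm\to\GL_d(F)$ has virtually
polycyclic image.
\item Every homomorphism $\Gm\to\GL_d(\Q)$ has virtually nilpotent image.
\end{enumerate}
\end{Thm}

For a finitely generated group $\Gm$, let $\kappa(\Gm)$ be the infimum of those
$\ep$ for which $\Gm$ is a quotient of the fundamental group of some $(M,g,f)$
satisfying Assumption~\ref{ass}.

\begin{Thm}\label{th:kappa}
Let $\Gm$ be finitely generated and either linear or virtually solvable.
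Then $\kappa(\Gm)=0$ if and only if $\Gm$ is virtually nilpotent.
\end{Thm}

\begin{Rem}\label{rem:kappa}
{\rm
Passing to a quotient does not increase $\kappa$. If $\Gm'\subset\Gm$ has finite
index $i$, then $\hat M/\Gm'$ is connected and covered by $i$ closed balls of
radius $D$. So its diameter is at most $2iD$, and
$\kappa(\Gm')\le4i^2\kappa(\Gm)$.
}
\end{Rem}

For a general group, Theorem~\ref{th:main} lets one replace the dimension by a
decomposition property of the word metric at a single scale.

\begin{Cor}\label{cor:general}
For each $\beta\in\N$ there is $k_\beta$ with the following property.
If Assumption~\ref{ass} holds and $S^{\beta k}$ is $k$-padding for some $k$ with
$k_\beta\le k\le\ep^{-1/2}$, then $\Gm$ is virtually nilpotent.
\end{Cor}

\section{Proof of Theorem~\ref{th:main}}

After rescaling the metric, we assume $D=1$ from now on.
Choose a Borel fundamental domain $\Omega$ for $\Gm$ inside the closed unit ball
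about $o$. Define $q:\hat M\to\Gm$ by $x\in q(x)\Omega$. Then
$q(\gm x)=\gm q(x)$, and $q(x)^{-1}q(y)\in S$ when $d(x,y)\le1$.
Subdividing a minimal geodesic, we get
\begin{equation}\label{eq:round}
d(x,y)\le k\quad\Longrightarrow\quad q(y)\in q(x)S^k
\end{equation}
for $k\in\N$. Conversely, $d(o,\gm o)\le3k$ for $\gm\in S^k$.

Let $P_t(x,dy)=p_t(x,y)\mathfrak m(dy)$ be the heat distribution of $\mathcal L$
on $\hat M$. It is a probability measure, and $p_t$ is symmetric and
$\Gm$-invariant. We collect three known estimates.

\begin{Lem}\label{lem:heat}
Let $0<t\le1/(2\ep)$. For $x,y\in\hat M$, a Borel set $A$ and a bounded
$1$-Lipschitz function $\psi$,
\begin{align}
|P_t(x,A)-P_t(y,A)|&\le d(x,y)/\sqrt t, \label{eq:TV}\\
P_t(\psi^2)(x)-P_t\psi(x)^2&\le 4t, \label{eq:var}\\
P_t(y,A)^2&\le P_t(x,A)\exp\left(d(x,y)^2/t\right). \label{eq:harnack}
\end{align}
\end{Lem}

\begin{Proof}
Set $\eta:=(1-\e^{-2\ep t})/(2\ep)$, so that $\eta\ge t/2$.
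The comparison theorem of \cite{KS} with $K=-\ep$ and $N=\infty$ bounds the left
side of \eqref{eq:TV} by the standard Gaussian measure of $[-u,u]$, where
$u=d(x,y)/(2\sqrt{2\eta})$. This is at most $d(x,y)/(2\sqrt{\pi\eta})$.
The local Poincar\'e inequality \cite[Theorem~4.7.2]{BGL} bounds the left side
of \eqref{eq:var} by $(\e^{2\ep t}-1)/\ep\le4t$.
Wang's Harnack inequality \cite{Wang}, \cite[Theorem~5.6.1]{BGL}, states that
\[
P_t\phi(y)^2\le P_t(\phi^2)(x)\exp\left(d(x,y)^2/(2\eta)\right)
\]
for bounded measurable $\phi\ge0$. Taking $\phi=1_A$ gives \eqref{eq:harnack}.
\end{Proof}

In the next two lemmata, $k$ and $E$ are as in Theorem~\ref{th:main} and
$t:=k^2/100$. Lemma~\ref{lem:heat} then applies at both times $t$ and $2t$.

\begin{Lem}\label{lem:cell}
For every $x\in\hat M$,
\begin{equation}\label{eq:cell}
\iint 1_E\left(q(y)^{-1}q(z)\right)P_t(x,dy)P_t(x,dz)\ge\frac1{16}.
\end{equation}
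\end{Lem}

\begin{Proof}
Let $\mu$ be the image of $P_t(x,\cdot)$ under $q$. For a cell $C$ of a
partition, set $C^\circ:=\{\gm\mid\gm S^k\subset C\}\subset C$.
By Definition~\ref{def:pad} and Fubini's theorem, some realization $(C_j)_j$ of
the random partition satisfies $\sum_j\mu(C_j^\circ)\ge3/4$.
It is enough to find $j$ with $\mu(C_j^\circ)\ge1/4$, because the integrand in
\eqref{eq:cell} equals $1$ when $q(y),q(z)\in C_j$.

Suppose there is no such $j$. The first partial sum of $\sum_j\mu(C_j^\circ)$
that reaches $1/4$ is then less than $1/2$. Hence the sets $q^{-1}(C_j^\circ)$
can be divided into two classes whose unions $A$ and $B$ both have
$P_t(x,\cdot)$-measure at least $1/4$. By \eqref{eq:round}, $d(A,B)\ge k$.
The function $\psi=\min\{d(\cdot,A),k\}$ vanishes on $A$ and equals $k$ on $B$.
Its variance is therefore at least
\[
k^2P_t(x,A)P_t(x,B)\ge k^2/16>4t,
\]
which contradicts \eqref{eq:var}.
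\end{Proof}

Lemma~\ref{lem:cell} does not say where the heavy cell is. In high dimension
the diffusion travels very far by time $t$, so it cannot be located by a
distance estimate. We use the symmetry of $p_t$ instead.

\begin{Lem}\label{lem:return}
There is $y\in\Omega$ with $P_{2t}(y,E\Omega)\ge1/16$.
\end{Lem}

\begin{Proof}
The function $1_E(q(y)^{-1}q(z))\,p_t(x,y)p_t(x,z)$ of $(x,y,z)$ is invariant
under the diagonal action of $\Gm$ on $\hat M^3$. Both
$\Omega\times\hat M\times\hat M$ and $\hat M\times\Omega\times\hat M$ are
fundamental domains for this action, so the integrals over them with respect to
$\mathfrak m^{\otimes3}$ agree. The first is at least $\mathfrak m(\Omega)/16$
by \eqref{eq:cell}. In the second we integrate out $x$, using symmetry and the
semigroup property, and obtain $\int_\Omega P_{2t}(y,E\Omega)\,\mathfrak m(dy)$.
Since $0<\mathfrak m(\Omega)<\infty$, the claim follows.
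\end{Proof}

\begin{tProof}{Theorem~\ref{th:main}}
Take $y$ as in Lemma~\ref{lem:return}. For $w\in W$ we have
$P_{2t}(wy,wE\Omega)\ge1/16$ and $d(o,wy)\le3r+1\le4r$.
Since $2t=k^2/50$, \eqref{eq:harnack} gives
\[
P_{2t}(o,wE\Omega)\ge\frac1{256}\exp\left(-\frac{800\,r^2}{k^2}\right).
\]
The sets $wE\Omega$ are disjoint, so summing over $w$ proves \eqref{eq:pack}.
\end{tProof}

\begin{tProof}{Corollary~\ref{cor:general}}
Set $E=S^{\beta k}$ and $A=E^2$. Let $W\subset A^2=S^{4\beta k}$ be maximal
such that the sets $wE$ are disjoint. Then $A^2\subset WA$, and
\eqref{eq:pack} gives $|A^2|\le C|A|$ with $C=256\exp(12800\beta^2)$.
By \cite[Corollary~11.2]{BGT}, there is $r(C)$ such that a group generated by a
finite symmetric set $S\ni1$ is virtually nilpotent whenever some finite set
$A\supset S^{r(C)}$ satisfies $|A^2|\le C|A|$. Take $k_\beta=r(C)$.
\end{tProof}

\section{Actions on trees}

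Let $\Gm$ act isometrically on an $\R$-tree $(T,d_T)$.
We use the following standard facts (see \cite[\S1]{CM}).
The infimum $\ell(\gm):=\inf_yd_T(y,\gm y)$ is attained on a closed subtree
$A_\gm$, and
\begin{equation}\label{eq:disp}
d_T(y,\gm y)=\ell(\gm)+2d_T(y,A_\gm).
\end{equation}
If $\ell(\gm)>0$, then $A_\gm$ is a line which $\gm$ translates by $\ell(\gm)$.
If $A_\gm\cap A_{\gm'}=\emptyset$, then
\begin{equation}\label{eq:prod}
\ell(\gm\gm')=\ell(\gm)+\ell(\gm')+2d_T(A_\gm,A_{\gm'}).
\end{equation}
Finitely many pairwise intersecting subtrees have a common point.

We need a place in $T$ which $S$ moves little and at which the orbit branches
at once. Since a generator may reverse a long segment, we use a pair of points
for this purpose. Let $d_H$ denote the Hausdorff distance.

\begin{Lem}\label{lem:branch}
Suppose that the action has neither a fixed point nor an invariant line.
After rescaling $d_T$, there are a two-point set $P\subset T$ and $p^*\in P$
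such that:
\begin{enumerate}
\item $d_H(P,sP)\le8$ for all $s\in S$.
\item For each $n\in\N$ there is $W_n\subset S^{8n}$ with $|W_n|=2^n$ and
$d_T(wp^*,w'p^*)\ge2n-10$ for distinct $w,w'\in W_n$.
\end{enumerate}
\end{Lem}

\begin{Proof}
Let $\ell$ be the maximum of $\ell(\gm)$ over $\gm\in S^2$.
By \eqref{eq:disp} and \eqref{eq:prod}, the subtrees
$\{y\mid d_T(y,sy)\le\ell\}$, $s\in S$, meet pairwise. Let $y$ be a common
point. There is no fixed point, so $\ell>0$, and we rescale to $\ell=1$.
Take $h\in S^2$ with $\ell(h)=1$ and set $A:=A_h$. Since $d_T(y,hy)\le2$, we
have $d_T(y,A)\le1/2$. Parametrize $A$ isometrically by $c:\R\to A$ so that
$hc(u)=c(u+1)$ and $c(0)$ is the projection of $y$. Then
\begin{equation}\label{eq:base}
d_T(c(0),sc(0))\le2\qquad(s\in S).
\end{equation}

Consider the continuous function
\[
\delta(u):=\max_{s\in S}\max\{d_T(sc(u),A),\,d_T(sc(-u),A)\},\qquad u\ge0 .
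\]
We have $\delta(0)\le2$, and $\delta$ is unbounded because $sA\ne A$ for some
$s\in S$. Fix $u>0$ with $\delta(u)=3$ and put $P:=\{c(u),c(-u)\}$.
For $s\in S$, each point of $sP$ is within distance $3$ of $A$, and by
\eqref{eq:base} its distance from $c(0)$ lies in $[u-2,u+2]$.
Its projection to $A$ is therefore within distance $5$ of $P$, and the point
itself is within distance $8$ of $P$. Applying this also to $s^{-1}$ gives the
first assertion.

Replacing $h$ by $h^{-1}$ and reversing $c$ if necessary, we may assume
$d_T(sc(u),A)=3$ for some $s\in S$. Let $p$ be the projection of $sc(u)$ to $A$,
and choose $p^*\in P$ with $d_T(p,p^*)\le5$. The element $h':=shs^{-1}\in S^4$
satisfies $h'sc(v)=sc(v+1)$ for $v\in\R$. Call the components of
$T\setminus\{p\}$ directions. We claim that there are $h_1\in S^2$ and
$h_2\in S^6$ with $d_T(p,h_ip)\ge1$ and the following property:
\begin{itemize}
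\item[($*$)] $h_1p$ and $h_2p$ lie in different directions, and neither of
these directions contains $h_1^{-1}p$ or $h_2^{-1}p$.
\end{itemize}

Suppose first that $sA$ meets $A$. As $d_T(sc(0),A)<d_T(sc(u),A)$, the line
$v\mapsto sc(v)$ leaves $A$ at $p$ as $v$ increases. So the direction of $h'p$
is not one of the two directions of $A$, and it differs from that of
$h'^{-1}p$. Take $h_2=h'$ and $h_1=h^{\pm1}$, with the sign chosen so that
$h_1p$ and $h'^{-1}p$ lie in different directions.

Suppose next that $sA$ and $A$ are disjoint. Then $p$ is the endpoint on $A$ of
the shortest segment joining them. Take $h_1=h$ and $h_2=h'h$.
Both $h'A$ and $h'^{-1}A$ lie in the direction of that segment. Hence so do
$h_2p$ and $h'^{-1}p$, and $d_T(p,h_2p)\ge1$. The point
$h_2^{-1}p=h^{-1}h'^{-1}p$ projects to $h^{-1}p$ on $A$, so it lies in the same
direction as $h_1^{-1}p$. This proves the claim.

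By ($*$), for any word $h_{i_1}\cdots h_{i_j}$ the path through
$p,\ h_{i_1}p,\ h_{i_1}h_{i_2}p,\dots$ does not backtrack, and hence is a
geodesic. Words with different first letters give geodesics leaving $p$ in
different directions. Let $W_n$ consist of the elements $vh_1^n\in S^{8n}$,
where $v$ runs over the words of length $n$ in $h_1$ and $h_2$.
After cancelling a common prefix, we see that two such elements with different
$v$ send $p$ to points at distance at least $2n$. The second assertion follows.
\end{Proof}

\begin{Lem}\label{lem:treepad}
With $P$ as in Lemma~\ref{lem:branch}, the set
$E:=\{\gm\mid d_H(P,\gm P)\le256k\}$ is $k$-padding for every $k\in\N$.
\end{Lem}

\begin{Proof}
Set $\rho=8k$. Fix $y_0\in T$, and write $|y|=d_T(y_0,y)$ and
$(y|z)=(|y|+|z|-d_T(y,z))/2$. In a tree,
$(y|z)\ge\min\{(y|x),(x|z)\}$. Divide $\R$ into intervals $[l,l+16\rho)$ with a
uniformly distributed offset. Declare $y\sim z$ if $|y|$ and $|z|$ lie in the
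same interval $[l,l+16\rho)$ and $(y|z)\ge l$. This is an equivalence relation
whose classes have diameter at most $32\rho=256k$.

If $d_T(y,z)\le\rho$, then $(y|z)\ge|y|-\rho$. So the closed $\rho$-ball about
$y$ lies in one class whenever $[|y|-\rho,|y|+\rho]$ lies in one interval.
This event has probability $7/8$.

Put $\gm$ and $\gm'$ in the same cell if $\gm P$ and $\gm'P$ meet exactly the
same classes. Then $\gm^{-1}\gm'\in E$. For fixed $\gm$, with probability at
least $3/4$, each of the two $\rho$-balls about the points of $\gm P$ lies in
one class. Since $d_H(\gm P,\gm'P)\le\rho$ for $\gm'\in\gm S^k$, the set
$\gm S^k$ then lies in one cell.
\end{Proof}

\begin{tProof}{Theorem~\ref{th:tree}}
Suppose that some action has neither a fixed point nor an invariant line.
Set $k=10^8$ and $n=520k$, so that $\ep k^2\le1$. Take $W_n$ and $E$ from the
two lemmata. If $w,w'\in W_n$ and $wE\cap w'E\neq\emptyset$, then $w'p^*$ is
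within distance $512k$ of one of the two points of $wP$.
Since $2n-10>1024k$, for each $w$ there are at most two such $w'$, including
$w$ itself. Hence we can select at least half of $W_n$ so that the sets $wE$
are disjoint. Theorem~\ref{th:main} with $r=8n=4160k$ gives
\[
2^{520k-1}\le256\exp(800\cdot4160^2),
\]
which is false for $k=10^8$.

The last assertion follows from a known criterion. If $\Gm$ is finitely
generated and $[\Gm,\Gm]$ is not, then some nonzero character of $\Gm$ lies
outside the Bieri--Neumann--Strebel invariant \cite[Theorem~B1]{BNS}.
By \cite{Brown}, such a character comes from an action on an $\R$-tree with no
fixed point and no invariant line.
\end{tProof}

\section{Affine actions}

At scales where the dilation factors are not close to $1$, the group
$\Aff(\C)$ behaves like a group acting on a tree with a fixed end.
We apply Theorem~\ref{th:main} at such a scale.

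\begin{tProof}{Theorem~\ref{th:affine}}
We may assume $\tau>0$. Set $m=\lceil2/\tau\rceil$, $\sigma=m\tau\ge2$ and
$U=S^m$. Then $|\log|a(\gm)||\le\sigma$ on $U$, and some $h\in U$ has linear
part $\alpha$ with $|\alpha|=\e^{-\sigma}<1/7$. Change the coordinate on $\C$
so that $hz=\alpha z$. There is no common fixed point, so after rescaling the
coordinate we have $\max_U|b|=1$. Let this maximum be attained at $s\in U$.
Put $k=10^6$ and $\rho=k\sigma$. Since $b(\gm\gm')=b(\gm)+a(\gm)b(\gm')$,
\begin{equation}\label{eq:ab}
|\log|a(\gm)||\le\rho,\qquad
|b(\gm)|\le\sum_{j=0}^{k-1}\e^{j\sigma}\le\e^\rho\qquad(\gm\in U^k).
\end{equation}

We first show that $E:=\{\gm\mid|b(\gm)|\le\e^{19\rho}\}$ is $mk$-padding.
Divide $\R$ into intervals $[H-16\rho,H)$ with a uniformly distributed offset.
For each interval, divide $\C$ into squares of side $32\e^{H+\rho}$ with an
independent uniform offset. Put two elements of $\Gm$ in the same cell if their
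values of $\log|a|$ lie in the same interval and their values of $b$ lie in the
same square of the corresponding grid. For such elements,
\[
|b(\gm^{-1}\gm')|=\frac{|b(\gm')-b(\gm)|}{|a(\gm)|}
\le32\sqrt2\,\e^{17\rho}\le\e^{19\rho}.
\]
Now fix $\gm$, and let $[H-16\rho,H)$ contain $\log|a(\gm)|$.
By \eqref{eq:ab}, on $\gm U^k$ the function $\log|a|$ stays within $\rho$ of
$\log|a(\gm)|$, and $b$ stays within $\e^{H+\rho}$ of $b(\gm)$.
The probability of leaving the interval is thus at most $1/8$, and so is the
probability of leaving the square. Hence $E$ is $mk$-padding.

Next we construct disjoint translates. Let $h_0=h$ and $h_1=shs^{-1}\in U^3$.
Then $h_iz=\alpha z+i\beta$ for the indices $i\in\{0,1\}$, where
$\beta=(1-\alpha)b(s)$ and $|\beta|\ge6/7$. Set $n=20k$. The element
$w=h_{i_1}\cdots h_{i_n}h^n\in U^{4n}$ acts by
\[
wz=\alpha^{2n}z+\beta\sum_{j=1}^ni_j\alpha^{j-1}.
\]
For two different index sequences, the first place where they differ gives
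\[
|b(w)-b(w')|\ge|\beta||\alpha|^{n-1}\left(1-\frac{|\alpha|}{1-|\alpha|}\right)
\ge|\alpha|^n .
\]
On $wE$, the function $b$ stays within
$|\alpha|^{2n}\e^{19\rho}=\e^{-\rho}|\alpha|^n<|\alpha|^n/2$ of $b(w)$.
So these $2^n$ sets $wE$, with $w\in S^{80mk}$, are disjoint.

If $\ep(mk)^2\le1$, Theorem~\ref{th:main} would give
$2^{20k}\le256\exp(800\cdot80^2)$, which is false. Hence $\ep>(mk)^{-2}$.
Since $m\le3/\min\{\tau,1\}$, the assertion follows.
\end{tProof}

\section{Linear and solvable groups}

We begin with the consequence of the total variation estimate.

\begin{Prop}\label{prop:free}
Suppose that Assumption~\ref{ass} holds and that $\gm_1,\gm_2\in S^N$ freely
generate a free group. Then $\ep\ge1/(882N^2)$.
\end{Prop}

\begin{Proof}
Let $t=1/(2\ep)$ and $\mu(A):=P_t(o,A\Omega)$ for $A\subset\Gm$.
Since $\mu(A)=P_t(\gm o,\gm A\Omega)$, \eqref{eq:TV} gives
\[
|\mu(\gm A)-\mu(A)|\le\theta:=3N\sqrt{2\ep}\qquad(\gm\in S^N).
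\]
Choose representatives of the right cosets of $\langle\gm_1,\gm_2\rangle$.
Let $A$ consist of the products $wv$, where $v$ is a representative and $w$ is
a reduced word beginning with $\gm_1^{\pm1}$. Then $A\cup\gm_1A=\Gm$, while
$A$, $\gm_2A$ and $\gm_2^{-1}A$ are disjoint. Thus $2\mu(A)\ge1-\theta$ and
$3\mu(A)\le1+2\theta$, which forces $\theta\ge1/7$.
\end{Proof}

We will use the following results on a finitely generated group $\Lm$.
Generating sets are finite and symmetric and contain the identity.
\begin{itemize}
\item[(A)] If $\Lm\subset\GL_d(F)$ is not virtually solvable, there is $N$ such
that, for every generating set $S$, the set $S^N$ contains two free generators
of a free group \cite{BG}. One can take $N$ depending only on $d$ \cite{Br2}.
This refinement is needed only for Theorem~\ref{th:linear}.
\item[(B)] If $\Lm$ is solvable and not virtually nilpotent, then a subgroup of
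finite index has a homomorphism to $\Aff(F)$, for some field $F$, whose image
is not virtually nilpotent \cite{Gro,Br1}.
\item[(C)] If $F$ is algebraically closed and $\Lm\subset\GL_d(F)$ is virtually
solvable, then $\Lm$ has a triangularizable normal subgroup of finite index.
For $F=\C$ the index can be bounded in terms of $d$
\cite[Chapters~3 and~10]{Weh}.
\end{itemize}

\begin{Lem}\label{lem:aff}
Let $\Lm\subset\Aff(F)$ be finitely generated and nonabelian, and suppose that
its group $a(\Lm)$ of linear parts is infinite. Then $\kappa(\Lm)>0$.
If $F$ has characteristic $0$ and all elements of $a(\Lm)$ are algebraic of
degree at most $\nu$, then $\kappa(\Lm)\ge c_\nu$, where $c_\nu>0$ depends only
on $\nu$.
\end{Lem}

\begin{Proof}
Suppose that Assumption~\ref{ass} holds with $\Gm=\Lm$ and $\ep\le\ep_0$.
We must bound $\ep$ from below. By Theorem~\ref{th:tree}, $B:=[\Lm,\Lm]$ is a
nonzero finitely generated subgroup of $(F,+)$. The infinite group $a(\Lm)$
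acts freely on $B\setminus\{0\}$ by multiplication. So $B$ is infinite and $F$
has characteristic $0$. By the Cayley--Hamilton theorem, the elements of
$a(\Lm)$ are algebraic integers of degree at most the rank of $B$.
It therefore suffices to prove the second assertion.

As $a(\Lm)$ is infinite and abelian, some $a(s)$ with $s\in S$ is not a root of
unity. By Kronecker's theorem it has a conjugate of modulus greater than $1$.
Only finitely many algebraic integers of degree at most $\nu$ have all their
conjugates in a given disc. So this modulus can be taken to be at least
$\e^{\tau_\nu}$, where $\tau_\nu\in(0,1]$ depends only on $\nu$.
We may assume that $F$ is finitely generated. The corresponding embedding of
$\Q(a(s))$ then extends to an embedding $F\to\C$. The resulting action of $\Lm$
on $\C$ has no common fixed point, since $\Lm$ is nonabelian.
Theorem~\ref{th:affine} gives $\ep\ge\ep_0\tau_\nu^2=:c_\nu$.
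\end{Proof}

\begin{tProof}{Theorems~\ref{th:kappa} and~\ref{th:intro}}
Let $\kappa(\Gm)=0$. If $\Gm$ is linear, then (A) and
Proposition~\ref{prop:free} show that it is virtually solvable. So $\Gm$ is
virtually solvable in either case. Suppose that it is not virtually nilpotent.
By (B), a subgroup of finite index maps onto a group $\Lm\subset\Aff(F)$ which
is not virtually nilpotent. Such a group is nonabelian, and $a(\Lm)$ is
infinite. Remark~\ref{rem:kappa} gives $\kappa(\Lm)=0$, which contradicts
Lemma~\ref{lem:aff}.

The converse is classical, and we recall the construction. Let $\Gm$ be
virtually nilpotent and $\Gm_0$ a torsion-free normal subgroup of finite index.
There are a simply connected nilpotent Lie group $G$ and a finite group $\Phi$
of automorphisms of $G$ such that $\Gm$ acts properly and cocompactly on $G$
through $G\rtimes\Phi$ (see \cite{Dek}). Split the Lie algebra along its lower
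central series into $\Phi$-invariant subspaces $V_j$, and choose a
$\Phi$-invariant inner product for which they are orthogonal. Multiply lengths
in $V_j$ by $\theta^{3^j}$. As $\theta\to0$, the structure constants in an
orthonormal basis, the curvature and the diameter of $G/\Gm$ all tend to $0$.
Embed $\Gm/\Gm_0$ in some $\mathrm{SU}(l)$, equipped with a small bi-invariant
metric. Then $\Gm$ acts freely on $G\times\mathrm{SU}(l)$, and the quotients
are the manifolds required in Theorem~\ref{th:intro}.
\end{tProof}

\begin{tProof}{Theorem~\ref{th:linear}}
Let $\Lm$ be the image, so that $\kappa(\Lm)\le\ep_d$. If $\ep_d$ is small
enough in terms of $d$, then (A) and Proposition~\ref{prop:free} show that
$\Lm$ is virtually solvable.

For the first assertion we may assume that $F$ is algebraically closed.
Let $\Lm_0$ be the subgroup given by (C). Let $V$ be the direct sum of the
composition factors of the $\Lm$-module $F^d$. The kernel $U$ of the action on
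$V$ is unipotent, hence nilpotent. By Clifford's theorem, $\Lm_0$ acts
semisimply on $V$, hence diagonalizably. Its weight spaces, at most $d$ in
number, are permuted by $\Lm$. Let $\Lm_1$ be the kernel of this permutation
action, which has index at most $d!$.

The image of $\Lm_0$ in $\Lm_1/U$ is central and of finite index.
By Schur's theorem, $\Lm_1/U$ has a finite commutator subgroup, so
$[\Lm_1,\Lm_1]$ is virtually nilpotent. If $4(d!)^2\ep_d<\ep_0$, then
$[\Lm_1,\Lm_1]$ is also finitely generated, by Remark~\ref{rem:kappa} and
Theorem~\ref{th:tree}. It is thus virtually polycyclic, and so are $\Lm_1$ and
$\Lm$.

For the second assertion, suppose that $\Lm\subset\GL_d(\Q)$ is not virtually
nilpotent. By (C), a subgroup $\Lm_0$ of index at most $i(d)$ is triangular
over $\C$. Let $\chi_1,\dots,\chi_d$ be its diagonal characters.
Its Zariski closure is a semidirect product $G=R\rtimes H$, with $R$ unipotent
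and $H$ diagonalizable. The weights of $H$ on $R/[R,R]$ are of the form
$\chi_j/\chi_l$. If all of them had finite order, the identity component of $H$
would centralize $R$, and $G$ would be virtually nilpotent. So some weight $a$
has infinite order.

Projecting $R/[R,R]$ onto a line of weight $a$ defines a homomorphism
$G\to\Aff(\C)$ with linear part $a$, whose image contains all translations.
By Zariski density, the image of $\Lm_0$ is nonabelian and $a(\Lm_0)$ is
infinite. Each element of $a(\Lm_0)$ is a ratio of two eigenvalues of a
rational $d\times d$ matrix, so it has degree at most $d^2$.
Lemma~\ref{lem:aff} and Remark~\ref{rem:kappa} give
$4i(d)^2\ep_d\ge c_{d^2}$. This is impossible for small $\ep_d$.
\end{tProof}

\section{Sharpness}

The next example shows that ``polycyclic'' cannot be replaced by ``nilpotent''
in the first part of Theorem~\ref{th:linear}, even for $d=2$. It also shows
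that $\ep_d$ must tend to $0$ in the second part, and that the group must be
held fixed in Theorem~\ref{th:intro}.

\begin{Prop}\label{prop:example}
For $n\ge2$, let $\lambda>1$ be the positive root of $x^n-x-1$, and let
$\Gm_n=\Z[\lambda]\rtimes\Z$, where the generator of $\Z$ acts by
multiplication by $\lambda$. Then $\Gm_n$ is polycyclic, is not virtually
nilpotent, and embeds in both $\GL_2(\R)$ and $\GL_{n+1}(\Z)$. Moreover,
\[
\ep_0\frac{(\log2)^2}{n^2}\le\kappa(\Gm_n)\le\frac{4(\log n)^2}{n},
\]
and the upper bound is realized by a manifold with $f=0$ and fundamental group
$\Gm_n$.
\end{Prop}

\begin{Proof}
The polynomial is irreducible \cite{Sel}, so $\Z[\lambda]\cong\Z^n$.
The algebraic assertions follow, since $\lambda$ is a unit and not a root of
unity. In the action $\Gm_n\subset\Aff(\R)$, every symmetric generating set
contains an element with linear part at least $\lambda>2^{1/n}$.
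Theorem~\ref{th:affine} gives the lower bound.

Let $\lambda_1,\dots,\lambda_n$ be the roots and $a_j=\log|\lambda_j|$.
Then $\sum_ja_j=0$. From $|\lambda_j|^n=|1+\lambda_j|$ we get
$1-\e^{a_j}\le\e^{na_j}\le3$, and hence $|a_j|\le2(\log n)/n$.
Use the real and complex embeddings to put real coordinates $x_1,\dots,x_n$ on
$\Z[\lambda]\otimes\R$. For $\theta>0$, the metric
\[
du^2+\theta^2\sum_{j=1}^n\e^{-2a_ju}dx_j^2
\]
on $\R\times(\Z[\lambda]\otimes\R)$ is invariant under translations in $x$ and
under $(u,x)\mapsto(u+1,\lambda x)$. The quotient by $\Gm_n$ is a torus bundle
over a circle of length $1$, and its diameter is at most $1$ for small
$\theta$. The Ricci tensor is diagonal. Its eigenvalue is $-\sum_ja_j^2$ in the
$u$-direction and $-a_j\sum_la_l=0$ in the $x_j$-direction.
This gives the upper bound.
\end{Proof}

\begin{Rem}
{\rm
The estimates in Lemma~\ref{lem:heat}, and hence Proposition~\ref{prop:free},
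also hold for the non-gradient drifts considered in \cite{KS}.
Lemma~\ref{lem:return} uses the symmetry of the heat kernel, so our proof of
Theorem~\ref{th:main} does not cover such drifts.
}
\end{Rem}

\end{document}
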